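\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Leb}{Leb}

\title{Large volume limit of the Lyapunov spectrum for deterministic coupled map lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider expanding circle maps that are weakly coupled on a periodic lattice of side $L$ in any dimension. The evolution is deterministic, autonomous and translation invariant. We prove that for almost every smooth coupling function, in the sense of prevalence, the distribution of the Lyapunov exponents converges as $L\to\infty$, with a power law bound on the finite size correction. This answers Ruelle's question on the large volume limit for typical lattices of Bunimovich--Sinai type. The limits of long time and large volume commute, and the moduli of the eigenvalues of the Jacobian yield the same distribution as its singular values. One step of the proof resembles a mechanism known from products of Ginibre matrices, where an integration over angles decouples the problem. We insert the angles by hand and show that a typical deterministic system is insensitive to them.
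\end{abstract}

\section{Introduction}

A chaotic system that extends in space has as many Lyapunov exponents as degrees of freedom. Its entropy and the dimension of its attractor are estimated from these exponents, and both are expected to be proportional to the volume. This picture of extensive chaos underlies much of the work on turbulence, oscillator chains and pattern formation \cite{PP}.

In 1982 Ruelle proposed that the exponents themselves have a limiting density per unit volume \cite{Ruelle}. Such a limit was soon observed for anharmonic chains \cite{LPR} and coupled map lattices \cite{Kaneko}, and it was studied in random matrix models of chains \cite{EW}. The mathematical difficulty is the order of the limits. Lyapunov exponents are defined by sending the time to infinity in a fixed volume, and by then every site has felt the whole system. The opposite order is more tractable. It was used by Sinai for particle systems \cite{Sinai}, and there is a multiplicative ergodic theorem that works directly in infinite dimension \cite{BHL}. These results do not determine the exponents of large finite systems.

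The original order is well understood for mean field models with independent random factors. Newman computed the exponents of products of Gaussian matrices and found the triangular law \cite{Newman}, which is now known to be universal \cite{IN,HJ}. Estimates with explicit dependence on the dimension were recently obtained for block Anderson models \cite{Drogin}. Our comparison of eigenvalues with singular values follows the work of Akemann, Burda and Kieburg on Ginibre matrices \cite{ABK}. They found that the moduli of the eigenvalues of the product give the same exponents as its singular values, because the integration over the angles turns a determinant into a permanent of decoupled terms. They also showed that the limits of many factors and of large dimension commute on the global scale. The equality of the two kinds of exponents was extended to isotropic ensembles by Reddy \cite{Reddy}.

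Among deterministic extended systems, the best understood are the lattices of weakly coupled expanding maps introduced by Bunimovich and Sinai \cite{BS}. Their natural measures have a thermodynamic limit and mix exponentially in space and time \cite{BK,JP,KL}. This controls the sum of all exponents, which is the average of a quasi-local observable, but not their distribution. Weak coupling is of little direct help here, since the unperturbed spectrum is completely degenerate. We know of no proof of Ruelle's limit for these lattices.

In this paper we prove that the limit exists for almost every weak coupling. The expanding circle map, the lattice dimension and the finite range of the coupling are arbitrary. One fixed coupling function acts at all sites and times and for all lattice sizes, and there is no noise. The limiting distribution is the one obtained in the opposite order of limits. The finite size correction is at most $L^{-1/8}$, up to logarithms, when tested against the functions $(\gamma-u)_+$. The precise statement is in subsection~\ref{sec:main}. We do not show that the exceptional null set of couplings is empty.

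We use an integration over angles, loosely analogous to that of \cite{ABK}, as a tool for lower bounds. After small random phases are attached to the Jacobians, an integration over the angles bounds the eigenvalues of a long product from below by decoupled minors of short products. Translation invariance takes over the role of isotropy. This is made possible by Gurvits' extension of the van der Waerden inequality for permanents \cite{Gurvits}, whose application to principal minors is in the spirit of \cite{AO,SV}. To remove the phases, we use that the values of a typical function along an orbit do not determine its derivatives there. Related perturbation arguments appear in \cite{KH,Chu}, and an induction over time scales for Lyapunov exponents appears in \cite{GS}.

We proceed in the following order. Section~\ref{sec:model} introduces the lattice and the properties of its orbits that we need. In Section~\ref{sec:sv} the singular values give the candidate limit and an upper bound. In Section~\ref{sec:ev} the eigenvalues give the lower bound. The two are combined in Section~\ref{sec:limit}, and Section~\ref{sec:concl} concludes. The appendices contain the inequality for minors and the estimates on the orbits.

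\section{Time evolution of a coupled map lattice}\label{sec:model}

Let $\T=\R/\Z$, and let $f$ be a $C^3$ map of $\T$ of degree $q$ with $f'\geq\lambda>1$. We fix a finite set $U\subset\Z^d$ containing $0$ and an integer $r\geq3$. The lattice $\Lambda=(\Z/L\Z)^d$ has $N=L^d$ sites, and $L$ is always assumed large in terms of $f$ and $U$. A real function $g\in C^r(\T^U)$ defines the evolution
\begin{equation}
x_{p+1}=F(x_p),\qquad F(x)_i=f(x_i)+g(x_{i+U})\pmod 1,
\end{equation}
on $\T^\Lambda$, where $x_{i+U}=(x_{i+v})_{v\in U}$. We call $g$ \emph{weak} if its partial derivatives of orders $0$ to $3$ are smaller than $\varepsilon$ in modulus. The number $\varepsilon>0$ depends only on $f$ and $U$ and is fixed in the appendices. The positive constants $C$ and $\kappa$ depend only on $f,U,r$ and may change from line to line.

Tangent vectors evolve with the product
\begin{equation}
\Pi(t)=X_t\cdots X_1,\qquad X_p=DF(x_{p-1}).
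\end{equation}
The factors are diagonally dominant, so there is an integer $u_0$ with $\|X_p^{\pm1}\|\leq e^{u_0-1}$.

The following four properties hold for every weak $g$. They are proved in Appendix~\ref{app:prop}. Distances between coordinates are measured in $\T$.

\begin{itemize}
\item[(P1)] There is a unique absolutely continuous invariant probability measure $\mu_L$. It is ergodic, translation invariant and equivalent to Lebesgue measure, and
\[
\|F^m_*\Leb-\mu_L\|_{\rm TV}\leq CNe^{-\kappa m}.
\]
We write $\langle\cdot\rangle$ or $\langle\cdot\rangle_L$ for the average over $x_0$ with respect to $\mu_L$.

\item[(P2)] If $(p,i)\neq(p',j)$, then $\Leb\{x_0:|x_{p,i}-x_{p',j}|\leq\rho\}\leq C\rho$.

\item[(P3)] Let $0<\eta\leq1/3$. Let $G_1,\ldots,G_K$ be functions of $x_0,\ldots,x_t$ with
\[
|G_k(x)-G_k(x')|\leq A\sum_{p,i}\log\bigl(1+|x_{p,i}-x'_{p,i}|/\eta\bigr).
\]
Then
\[
\langle\max_kG_k\rangle\leq\max_k\langle G_k\rangle+CA\sqrt{Nt\log K}\,\log^{d+2}(1/\eta).
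\]

\item[(P4)] Let $G$ depend on the $x_{p,i}$ with $0\leq p\leq t$ and $|i|_\infty\leq L/6$, and let it be $1$-Lipschitz in each of them. Then for all $L'\geq L$,
\[
|\langle G\rangle_L-\langle G\rangle_{L'}|\leq CtL^de^{-\kappa L}.
\]
\end{itemize}

By (P1) and Oseledets' theorem, the singular values of $\Pi(t)$ define exponents
\begin{equation}
\gamma_j=\lim_{t\to\infty}\frac{\log s_j(\Pi(t))}{t},\qquad \nu_L=\frac1N\sum_{j=1}^N\delta_{\gamma_j},
\end{equation}
which are the same for Lebesgue almost every initial point. Ruelle's question is whether $\nu_L$ converges.

For a matrix $M$ with singular values $s_j$ and eigenvalues $Z_j$ we put
\begin{equation}
\cS(M)=\sum_j\log^+s_j,\qquad \cE(M)=\sum_j\log^+|Z_j|.
\end{equation}
Weyl's inequalities give $\cE\leq\cS$. For $|u|\leq u_0$ let $Y_p=e^{-u}X_p$ and $\Pi_u(t)=Y_t\cdots Y_1$. We study
\begin{equation}\label{defPhi}
\Phi_{t,L}(u)=\frac{\langle\cS(\Pi_u(t))\rangle}{Nt},\qquad
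\Psi_{t,L}(u)=\frac{\langle\cE(\Pi_u(t))\rangle}{Nt},
\end{equation}
and
\begin{equation}
\Phi_{\infty,L}(u)=\lim_{t\to\infty}\Phi_{t,L}(u)=\int(\gamma-u)_+\,d\nu_L(\gamma).
\end{equation}
The functions \eqref{defPhi} are the corresponding integrals for the averaged distributions of $t^{-1}\log s_j$ and $t^{-1}\log|Z_j|$. All three are $1$-Lipschitz in $u$. The measures live on $[1-u_0,u_0-1]$, so their weak convergence is equivalent to the pointwise convergence of these functions. All bounds below are uniform in $|u|\leq u_0$.

It remains to say what almost every coupling means. With $\omega=r+|U|+1$ and independent standard Gaussian numbers $\alpha_k,\beta_k$, the series
\begin{equation}\label{probe}
h(z)=\sum_{k\in\Z^U}(1+|k|)^{-\omega}\bigl(\alpha_k\cos2\pi k\cdot z+\beta_k\sin2\pi k\cdot z\bigr)
\end{equation}
converges almost surely in $C^r(\T^U)$. A statement holds for \emph{almost every weak coupling} if, for every $g_0\in C^r(\T^U)$, the probability that $g_0+h$ is weak and violates it is zero. The exceptional set is then shy in the sense of \cite{HSY}, and in particular it has empty interior. The function $h$ is drawn only once and does not depend on the site, the time or $L$.

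\section{Upper bound from singular values}\label{sec:sv}

Everything in this section holds for every weak $g$. In subsection~\ref{sec:cubes} we show that $\Phi_{t,L}$ hardly depends on $L$ as long as the time is short. In subsection~\ref{sec:inf} we use this to define the spectrum of the infinite lattice.

\subsection{Reduction to decoupled cubes}\label{sec:cubes}

Let $t\leq L^{1/4}$ and $\ell=\lfloor L^{1/2}\rfloor$, and consider a lattice of side $L'\geq L$ with $N'$ sites. We place $\lfloor L'/\ell\rfloor^d$ disjoint cubes of side $\ell$ in it. In each $Y_p$ we set to zero every entry that does not join two sites of the same cube. This alters at most $CN'(1/\ell+\ell/L')$ rows of each factor. Hence the product changes by a matrix of rank
\begin{equation}
k\leq CtN'L^{-1/2}.
\end{equation}
Such a perturbation shifts the index of the singular values by at most $k$. Both products have norm at most $e^{Ct}$, so $\cS$ changes by at most $Ckt$. The truncated product is a direct sum over the cubes, and translation invariance gives
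\begin{equation}
\Phi_{t,L'}=\frac{\langle\cS(\Pi^\square)\rangle_{L'}}{t\ell^d}+O(L^{-1/4}).
\end{equation}
Here $\Pi^\square$ is the product of the restrictions of $Y_1,\ldots,Y_t$ to a cube around the origin. The function $\cS(\Pi^\square)$ is Lipschitz in each coordinate of the orbit, with constant at most $\ell^de^{Ct}$. By (P4) its average depends on $L'$ only through a term $O(e^{-\kappa L/2})$. We conclude that
\begin{equation}\label{local}
|\Phi_{t,L'}-\Phi_{t,L}|\leq CL^{-1/4}\qquad(L'\geq L\geq t^4).
\end{equation}

\subsection{The infinite lattice}\label{sec:inf}

Since $\cS(M)=\max_{0\leq k\leq N}\log\|\wedge^kM\|$, the functional $\cS$ is subadditive under products. The invariance of $\mu_L$ makes $t\Phi_{t,L}$ subadditive in $t$, and therefore
\begin{equation}\label{subadd}
\Phi_{\infty,L}\leq\Phi_{t,L}\leq\Phi_{t',L}+Ct'/t\qquad(t,t'\geq1).
\end{equation}
By \eqref{local} the limit $\Phi_{t,\infty}=\lim_{L\to\infty}\Phi_{t,L}$ exists, and it inherits the subadditivity. Hence there is a probability measure $\nu$ with
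\begin{equation}\label{defnu}
\Phi(u):=\lim_{t\to\infty}\Phi_{t,\infty}(u)=\inf_t\Phi_{t,\infty}(u)=\int(\gamma-u)_+\,d\nu(\gamma).
\end{equation}
This is the Lyapunov spectrum with the volume sent to infinity first. Equation \eqref{subadd} gives the upper bound $\limsup_L\Phi_{\infty,L}\leq\Phi$.

The reverse inequality cannot follow from locality alone. Take the constant matrix $X=3+\mathsf S$, where $\mathsf S$ is the shift. On a ring its exponents are $\log|3+e^{2\pi\mathrm{i}j/L}|$. On an open chain it is triangular, and all exponents equal $\log3$. Yet the two cases have the same $\Phi_{t,\infty}$.

\section{Lower bound from the moduli of eigenvalues}\label{sec:ev}

We now bound the eigenvalues of a product of length $\tau=nt$ from below by the singular values of a product of length $t\geq2$. In subsection~\ref{sec:angles} we insert phases and integrate over some of them. In subsection~\ref{sec:transl} the resulting bound is split into $n$ equal contributions. The phases are removed in subsection~\ref{sec:remove}, which is the only place where $g$ has to be typical.

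\subsection{Integration over the angles}\label{sec:angles}

We label by $a=(p,i,v)$, with $v\in U$, the entry $Y_a$ of $Y_p$ in position $(i,i+v)$. All other entries vanish. Let the $\xi_a$ be independent and uniform on the unit circle, and let $0<\eta\leq1/3$. A hat indicates that every $Y_a$ has been replaced by $Y_a+\eta\xi_a$.

Jensen's formula reads
\begin{equation}\label{jensen}
\E_\xi\log|\alpha+\beta\xi|=\log\max(|\alpha|,|\beta|).
\end{equation}
Let $P$ be a polynomial that is affine in each of several phases. Applying \eqref{jensen} to one phase after the other, we obtain
\begin{equation}\label{mahler}
\E_\xi\log|P(\xi)|\geq\log|c|\qquad\text{for every coefficient $c$ of $P$}.
\end{equation}
So the terms of $P$ cannot cancel each other after the integration. By the Cauchy--Binet formula, every minor of a product of matrices is affine in each single entry of each factor. Hence \eqref{mahler} applies to minors and to their sums.

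The eigenvalues enter through the characteristic polynomial. We put
\begin{equation}\label{defC}
\cC(M)=\frac12\log\sum_{k=0}^N|\tr\wedge^kM|^2,\qquad\text{so that}\qquad \cE\leq\cC\leq\cE+N\log2.
\end{equation}
The first inequality follows from Jensen's and Parseval's formulas for $\det(1+zM)$. The second follows from $|\tr\wedge^kM|\leq\binom Nke^{\cE(M)}$.

We single out the times $t,2t,\ldots,nt$ and write
\begin{equation}
\widehat\Pi_u(\tau)=\widehat Y_{nt}\widehat P_n\cdots\widehat Y_t\widehat P_1,\qquad P_j=Y_{jt-1}\cdots Y_{(j-1)t+1}.
\end{equation}
Consider $\tr\wedge^k\widehat\Pi_u(\tau)$ as a polynomial in the phases at these $n$ times. Choose sets $S_1,\ldots,S_n\subset\Lambda$ of size $k$, and put $S_0=S_n$. The only minor of order $k$ of $\widehat Y_{jt}$ that contains the monomial $\prod_{i\in S_j}\xi_{(jt,i,0)}$ is the principal minor on $S_j$. The coefficient of the product of these $n$ monomials is therefore
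\begin{equation}\label{coeff}
\eta^{nk}\prod_{j=1}^n\det(\widehat P_j)_{S_j,S_{j-1}}.
\end{equation}

Let $\mathsf M$ be the $nN\times nN$ matrix with the block $\widehat P_j$ in position $(j,j-1)$, where $j$ is taken modulo $n$, and with zero blocks elsewhere. Up to signs, its non-zero principal minors are among the products in \eqref{coeff}, with $0\leq k\leq N$. Denoting by $\E'$ the integral over the phases at the $n$ selected times, we get from \eqref{mahler}
\begin{equation}\label{wall}
\E'\,\cC(\widehat\Pi_u(\tau))\geq\max_S\log|\det\mathsf M_{S,S}|-nN\log(1/\eta).
\end{equation}

\subsection{Translation invariance in place of isotropy}\label{sec:transl}

In \eqref{coeff} consecutive blocks are still tied together, since the rows of one minor must be the columns of the next. For isotropic matrices this constraint would cost nothing, because all minors of a given order have the same distribution. In our case it suffices to satisfy it on average.

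Let $\mathsf M$ be any complex $m\times m$ matrix. Let $(\mathsf I,\mathsf J)$ be a random pair of index sets of equal size, such that each index belongs to $\mathsf I$ and to $\mathsf J$ with the same probability. In Appendix~\ref{app:minor} we show that
\begin{equation}\label{minors}
\max_S\log|\det\mathsf M_{S,S}|\geq\E\log|\det\mathsf M_{\mathsf I,\mathsf J}|-m.
\end{equation}

Fix $I,J\subset\Lambda$ with $|I|=|J|=k$, and let $y$ be uniform in $\Lambda$. In each of the $n$ blocks we select the rows $I+y$ and the columns $J+y$. Every index is then selected with probability $k/N$, both as a row and as a column. The selected minor of $\mathsf M$ is $\pm\prod_j\det(\widehat P_j)_{I+y,J+y}$. We define
\begin{equation}
G_{IJ}=\E_\xi\log|\det(\widehat P_1)_{I,J}|.
\end{equation}
Now we insert \eqref{minors} into \eqref{wall} and average over the remaining phases and over $x_0$. The measure $\mu_L$ is invariant under $F$ and under translations, so every block contributes $\langle G_{IJ}\rangle$. As $I$ and $J$ were arbitrary,
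\begin{equation}\label{decoupled}
\langle\E_\xi\,\cC(\widehat\Pi_u(\tau))\rangle\geq n\max_{I,J}\langle G_{IJ}\rangle-2nN\log(1/\eta).
\end{equation}

Next we exchange the maximum and the average. We discard the pairs $(I,J)$ whose minor vanishes identically as a polynomial in the $Y_a$. For the remaining pairs, of which there are at most $4^N$, the function $G_{IJ}$ is finite by \eqref{mahler}. By \eqref{jensen}, its dependence on a single entry $Y_a$ is an average of functions
\[
\log\max(|\alpha+\beta Y_a|,\eta|\beta|).
\]
Changing $Y_a$ by $\delta$ thus changes $G_{IJ}$ by at most $\log(1+|\delta|/\eta)$. Each entry is a Lipschitz function of $|U|$ coordinates of the orbit. Hence (P3) applies with $A=C$, and
\begin{equation}\label{swap}
\langle\max_{I,J}G_{IJ}\rangle\leq\max_{I,J}\langle G_{IJ}\rangle+CN\sqrt t\,\log^{d+2}(1/\eta).
\end{equation}

Finally, the constant term in \eqref{mahler} gives $G_{IJ}\geq\log|\det(P_1)_{I,J}|$. The norm of $\wedge^kP_1$ is at most $2^N$ times its largest entry. Since $\Pi_u(t)=Y_tP_1$, this gives
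\begin{equation}
\cS(\Pi_u(t))\leq\cS(P_1)+CN\leq\max_{I,J}G_{IJ}+CN.
\end{equation}
Together with \eqref{decoupled} and \eqref{swap} we have shown, for every weak $g$, that
\begin{equation}\label{withphases}
\frac{\langle\E_\xi\,\cC(\widehat\Pi_u(nt))\rangle}{Nnt}\geq\Phi_{t,L}(u)-C\,\frac{\log^{d+2}(1/\eta)}{\sqrt t}.
\end{equation}
The amplitude $\eta$ enters only through its logarithm. We can therefore afford phases that are smaller than a large inverse power of the space-time volume.

\subsection{Removing the phases}\label{sec:remove}

Given $L$ and $\tau$ we choose
\begin{equation}\label{scales}
\rho=(N\tau)^{-6},\qquad\eta=\rho^{\omega+2}.
\end{equation}
The effect of the phases on the orbit that starts at $x$ is measured by
\begin{equation}
\Delta(x)=\E_\xi\,\cC(\widehat\Pi_u(\tau))-\cC(\Pi_u(\tau)).
\end{equation}
We have $\Delta\geq0$, because $\cC$ is plurisubharmonic in the entries. For weak $g$ we also have $\Delta\leq CN\tau$, because $\cC\geq0$ and the factors are bounded.

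Let us switch on the phases one at a time. As a function of one entry, $\cC$ has the form $\log\|A+Y_aB\|$, where the vectors $A$ and $B$ do not depend on $Y_a$. If $B=0$ the phase has no effect. Otherwise $\|A+Y_aB\|\geq|Y_a-\zeta_a|\,\|B\|$, where $\zeta_a\in\mathbb C$ minimises this norm. Using $\log(1+y)\leq\sqrt y$ we obtain
\begin{equation}\label{telescope}
\Delta\leq\sum_a\E_\xi\log\Bigl(1+\frac{\eta}{|Y_a-\zeta_a|}\Bigr)\leq\sum_a\E_\xi\Bigl(\frac{\eta}{|Y_a-\zeta_a|}\Bigr)^{1/2}.
\end{equation}
The point $\zeta_a$ depends only on the phases and on the entries other than $Y_a$. The bound \eqref{telescope} holds whether or not $g$ is weak.

We put $g=g_0+h$ with $h$ as in \eqref{probe}. We draw $x_0$ from Lebesgue measure, independently of $h$, and estimate $\Delta(x_\tau)$. Up to time $2\tau$ the orbit evaluates $g$ at the points
\[
z_{p,i}=x_{p,i+U}\in\T^U,\qquad 0\leq p<2\tau,\quad i\in\Lambda.
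\]
We call the orbit \emph{separated} if their mutual distances in the maximum norm exceed $\rho$. For weak $g$, property (P2) shows that this fails with probability at most $C(N\tau)^2\rho$. Hence the orbits that are not separated contribute at most $C(N\tau)^{-3}$ to the mean of $\Delta(x_\tau)$.

To treat the separated orbits, we reveal $x_0$ and then the values $h(z_{p,i})$ in the order of increasing $p$. Each point of evaluation is determined by what has been revealed before. By induction, the conditional law of $h$ is Gaussian, with the same covariance as if the points had been fixed in advance. The revealed data determine the orbit, and so they determine whether it is separated. The entries that enter $\Delta(x_\tau)$ are
\begin{equation}
Y_{(p+1,i,v)}=e^{-u}\bigl[f'(x_{p,i})\delta_{v0}+\partial_vg_0(z_{p,i})+\partial_vh(z_{p,i})\bigr],\qquad\tau\leq p<2\tau.
\end{equation}
Fix one of them and condition also on all the others. It remains Gaussian, and we claim that on a separated orbit its standard deviation is at least $\rho^\omega/C$.

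Let $z^*$ be the corresponding point and $v$ the corresponding direction. Take a fixed smooth function $\psi$ that is supported in $(-1,1)^U$ and equals $1$ near the origin, and put
\begin{equation}
\varphi(z)=(z_v-z_v^*)\,\psi\bigl((z-z^*)/\rho\bigr).
\end{equation}
All the values and derivatives on which we have conditioned vanish for $\varphi$, whereas $\partial_v\varphi(z^*)=1$. Moreover, $\varphi$ can be written in the form \eqref{probe} with coefficients of $\ell^2$ norm at most $C\|\varphi\|_{C^\omega}\leq C\rho^{-\omega}$. Let $\mathcal L$ be $\partial_v$ at $z^*$ minus any linear combination of the conditioned functionals. Then $\mathcal L(\varphi)=1$, and the Cauchy--Schwarz inequality shows that $\mathcal L(h)$ has standard deviation at least $\rho^\omega/C$. The conditional variance is the minimum of the variance of $\mathcal L(h)$ over all such $\mathcal L$. This proves the claim.

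A real Gaussian variable $Y$ of standard deviation $\sigma$ satisfies $\E|Y-\zeta|^{-1/2}\leq C\sigma^{-1/2}$ for every complex $\zeta$. By \eqref{telescope} the separated orbits therefore contribute at most $CN\tau(\eta/\rho^\omega)^{1/2}=C(N\tau)^{-5}$. Altogether,
\begin{equation}\label{annealed}
\E_h\Bigl[\mathbf 1_{\{g\text{ weak}\}}\int\Delta(F^\tau x_0)\,dx_0\Bigr]\leq C(N\tau)^{-3}.
\end{equation}

We sum \eqref{annealed} over the multiples $u$ of $1/(N\tau)$ in $[-u_0,u_0]$, and then over all $L$ and $\tau$. The sum is finite and its terms are non-negative. Thus, for almost every weak coupling, the integral in \eqref{annealed} is at most $1$ for all sufficiently large $L$, all $\tau$ and all these $u$. From now on we fix such a coupling.

Let $\alpha>0$. If $\tau\geq L^\alpha$ and $L$ is large, (P1) gives
\begin{equation}\label{quenched}
\langle\Delta\rangle\leq1+CN^2\tau e^{-\kappa\tau}\leq2.
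\end{equation}
For $t\geq L^\alpha$ and $\tau=nt$ with $n\leq t$, the choice \eqref{scales} satisfies $\log(1/\eta)\leq C_\alpha\log t$. We combine \eqref{defC}, \eqref{withphases} and \eqref{quenched}, and pass to all $u$ by the Lipschitz property. The outcome of this section is that, for all large $L$,
\begin{equation}\label{key}
\Psi_{nt,L}\geq\Phi_{t,L}-C_\alpha\,\delta(t),\qquad\delta(t)=\frac{(\log t)^{d+2}}{\sqrt t},
\end{equation}
whenever $t\geq L^\alpha$ and $1\leq n\leq t$. The phases have disappeared, and \eqref{key} is a statement about the deterministic lattice.

\section{Large volume limit}\label{sec:limit}

The bound \eqref{key} does not allow $n\to\infty$ at fixed $t$. A long orbit returns arbitrarily close to itself, so the admissible amplitude $\eta$ tends to zero. We reach infinite time by iteration instead.

\subsection{Iteration over time scales}

We take $\alpha=1/9$ and $n=t$ in \eqref{key}. Since $\Psi\leq\Phi$,
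\begin{equation}\label{step}
\Phi_{t^2,L}\geq\Phi_{t,L}-C\delta(t)\qquad(t\geq L^{1/9}).
\end{equation}
We apply this to $t,t^2,t^4,\ldots$ and use $\sum_{j\geq0}\delta(t^{2^j})\leq C\delta(t)$. Together with \eqref{subadd} this yields
\begin{equation}\label{finiteL}
0\leq\Phi_{t,L}-\Phi_{\infty,L}\leq C\delta(t)\qquad(t\geq L^{1/9}).
\end{equation}

The same iteration works on the infinite lattice. For large $t$ we use \eqref{step} with $L=t^8$. At this size \eqref{local} applies to both $t$ and $t^2$, so $\Phi_{t^2,\infty}\geq\Phi_{t,\infty}-C\delta(t)$. Hence
\begin{equation}\label{infiniteL}
0\leq\Phi_{t,\infty}-\Phi\leq C\delta(t).
\end{equation}

\subsection{Commutativity of the limits}\label{sec:main}

For $t=\lfloor L^{1/4}\rfloor$ the three estimates \eqref{local}, \eqref{finiteL} and \eqref{infiniteL} hold at once. They give
\[
|\Phi_{\infty,L}-\Phi|\leq CL^{-1/8}(\log L)^{d+2}.
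\]
Now let $t$ and $L$ tend to infinity in any manner. By \eqref{subadd}, the lower limit of $\Phi_{t,L}$ is at least $\Phi$. Its upper limit is at most $\Phi_{t',\infty}$ for every $t'$, and hence at most $\Phi$. Finally, \eqref{key} with $n=1$ shows that $0\leq\Phi_{t,L}-\Psi_{t,L}\leq C_\alpha\delta(t)$ for $t\geq L^\alpha$. We have proved our main result.

\medskip
\noindent\textbf{Theorem.} \emph{Let $f$ be a $C^3$ circle map with $f'>1$, let $U\subset\Z^d$ be a finite set containing $0$, and let $r\geq3$. There is $\varepsilon>0$ such that the following holds for almost every $g\in C^r(\T^U)$ with $\|g\|_{C^3}<\varepsilon$. Here $\nu$ is the measure defined in \eqref{defnu}.}
\begin{itemize}
\item[(i)] \emph{The distribution $\nu_L$ of the Lyapunov exponents converges weakly to $\nu$. For all sufficiently large $L$,}
\begin{equation}
\sup_{|u|\leq u_0}\Bigl|\frac1{L^d}\sum_{j=1}^{L^d}(\gamma_j-u)_+-\int(\gamma-u)_+\,d\nu(\gamma)\Bigr|\leq C\,\frac{(\log L)^{d+2}}{L^{1/8}}.
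\end{equation}
\item[(ii)] \emph{The $\mu_L$-averaged distribution of the numbers $t^{-1}\log s_j(\Pi(t))$ converges weakly to $\nu$ whenever $t\to\infty$ and $L\to\infty$, in either order or simultaneously.}
\item[(iii)] \emph{The $\mu_L$-averaged distribution of the numbers $t^{-1}\log|Z_j(\Pi(t))|$ converges weakly to $\nu$ whenever $L\to\infty$ and $t\geq L^\alpha$ for some fixed $\alpha>0$.}
\end{itemize}

\section{Conclusions}\label{sec:concl}

We have shown that a typical deterministic lattice of weakly coupled expanding maps has a limiting Lyapunov spectrum. Two features of products of Ginibre matrices survive without randomness, isotropy or mean field coupling. The limits of long time and large size commute on the global scale, and eigenvalues and singular values lead to the same distribution. In our proof the second fact is the reason for the first, since singular values bound the exponents from above and eigenvalues supply the matching lower bound.

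Several questions remain. The argument gives no way to verify \eqref{quenched} for one prescribed coupling, and we do not know whether exceptional couplings exist. Weak coupling was used only for (P1)--(P4) and for the uniform bounds on the Jacobians, so the proof applies wherever these are available. Strongly coupled lattices with phase transitions, and the fluid equations that motivated Ruelle, are not covered. The exponent $1/8$ is unlikely to be optimal.

\appendix

\section{A lower bound for principal minors}\label{app:minor}

We use the following theorem of Gurvits \cite{Gurvits}. Let $Q_1,\ldots,Q_m$ be positive semi-definite Hermitian $m\times m$ matrices, and let $D(y)=\det\sum_ay_aQ_a$. Then the coefficient of $y_1\cdots y_m$ in $D$ is at least
\begin{equation}
\frac{m!}{m^m}\inf_{y_1,\ldots,y_m>0}\frac{D(y)}{y_1\cdots y_m}.
\end{equation}

We apply it to $D(y)=\det(\operatorname{diag}y+\mathsf M^\dagger(\operatorname{diag}y)\mathsf M)$. The Cauchy--Binet formula gives
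\begin{equation}\label{CB}
\frac{D(y)}{y_1\cdots y_m}=\sum_{|I|=|J|}|\det\mathsf M_{I,J}|^2\prod_{a\in I}y_a\prod_{a\in J}y_a^{-1}.
\end{equation}
The coefficient in question is thus $\sum_S|\det\mathsf M_{S,S}|^2$. The sum \eqref{CB} is at least its largest term. It is therefore at least the geometric mean of its terms with respect to the law of $(\mathsf I,\mathsf J)$. In this mean the $y_a$ cancel, because the marginal probabilities agree. With $m!/m^m\geq e^{-m}$ we find
\begin{equation}
2^m\max_S|\det\mathsf M_{S,S}|^2\geq e^{-m}\exp\bigl(2\,\E\log|\det\mathsf M_{\mathsf I,\mathsf J}|\bigr).
\end{equation}
This implies \eqref{minors}.

\section{Spin representation of the orbits}\label{app:spin}

Representing orbits as a spin system in space-time goes back to \cite{BS}, see also \cite{BK,JP}. We derive the form needed here.

Fix a final time $m$ and put $\Omega=\{0,\ldots,m\}\times\Lambda$. A \emph{line} is a set $\{0,\ldots,m\}\times\{i\}$. We lift $f$ to $\R$. For parameters $\chi\in[0,1]^\Omega$ we define $\cK:\R^\Omega\to\R^\Omega$ by $\cK(x)_{m,i}=x_{m,i}$ and
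\begin{equation}
\cK(x)_{p,i}=(1-\chi_{p,i})\,qx_{p,i}+\chi_{p,i}\bigl[f(x_{p,i})+g(x_{p,i+U})\bigr]-x_{p+1,i}\qquad(p<m).
\end{equation}
Our lattice corresponds to $\chi\equiv1$. Where $\chi=0$, the site evolves by the uncoupled map $x\mapsto qx$, which preserves Lebesgue measure.

Note that $q\geq\lambda$. For small $\varepsilon$, each lifted time step has a diagonally dominant derivative with bounded inverse. It is therefore a diffeomorphism of $\R^\Lambda$, and it turns a shift by $k\in\Z^\Lambda$ into a shift by $qk$. Hence $\cK$ is a diffeomorphism, and the orbits on the torus correspond bijectively to the \emph{spins} $\sigma=\cK(x)$ with
\[
\sigma_{p,i}\in\{0,\ldots,q-1\}\quad(p<m),\qquad\sigma_{m,i}\in[0,1).
\]
The point $x_p$ depends only on the spins at times $p,\ldots,m$. If $x_0$ has Lebesgue distribution, a change of variables shows that $\sigma$ has the density $e^{-H}$ with respect to the product of counting and Lebesgue measures, where
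\begin{equation}
H=\log\det D\cK(x(\sigma)).
\end{equation}
This function is defined for all real $\sigma$.

For a kernel $A_{ab}$ on $\Omega$, let $\|A\|_\kappa$ be the largest row or column sum of
\[
e^{\kappa|a-b|}\sup_{x,\chi}|A_{ab}|,
\]
where $|a-b|$ is the lattice distance. This norm is submultiplicative. We denote by $A^{\rm off}$ the part of $A$ that joins different lines.

We have $D\cK=\mathcal D-B+A$. Here $\mathcal D$ is diagonal, with entries at least $\lambda$ for $p<m$ and equal to $1$ for $p=m$. The matrix $B$ is the shift in time, and $A$ comes from $g$, so that $\|A\|_\kappa\leq C\varepsilon$. For $e^\kappa=\sqrt\lambda$ and small $\varepsilon$, the Neumann series for $R=(D\cK)^{-1}$ gives
\begin{equation}\label{Rbound}
R_{ca}=\frac{\partial x_c}{\partial\sigma_a},\qquad\|R\|_\kappa\leq C,\qquad\|R^{\rm off}\|_\kappa\leq C\varepsilon.
\end{equation}
With $\partial_c=\partial/\partial x_c$, the chain rule yields
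\begin{align}
\frac{\partial H}{\partial\sigma_a}&=\sum_cR_{ca}\tr(R\,\partial_cD\cK),\\
\frac{\partial^2H}{\partial\sigma_a\partial\sigma_b}&=\sum_{c,c'}R_{ca}R_{c'b}\Bigl[\tr(R\,\partial_c\partial_{c'}D\cK)-\tr(R\,\partial_cD\cK\,R\,\partial_{c'}D\cK)\nonumber\\
&\hspace{32mm}-\sum_w\frac{\partial H}{\partial\sigma_w}\,\partial_c\partial_{c'}\cK_w\Bigr].\label{hessian}
\end{align}
The second and third derivatives of $\cK_w$ are bounded. They vanish unless all indices lie within a bounded distance of $w$, and they are $O(\varepsilon)$ unless all indices lie on the line of $w$. Hence $|\partial H/\partial\sigma_a|\leq C$, and the bracket in \eqref{hessian} is a kernel of bounded norm. If $a$ and $b$ lie on different lines, every term in \eqref{hessian} contains either a derivative of $g$ or a factor $R^{\rm off}$. The kernel $J_{ab}=q^2\sup|\partial^2H/\partial\sigma_a\partial\sigma_b|$ therefore satisfies
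\begin{equation}\label{Jbound}
\|J\|_\kappa\leq C,\qquad\|J^{\rm off}\|_\kappa\leq C\varepsilon.
\end{equation}

We also need derivatives with respect to $\chi$ at fixed $\sigma$. The map $(x,\chi)\mapsto(\cK(x),\chi)$ has the same Jacobian determinant as $\cK$. Its derivative is block triangular, with the bounded diagonal matrix $\partial\cK/\partial\chi$ as the additional block. Formula \eqref{hessian} applies to this map as well and gives
\begin{equation}\label{chibound}
\Bigl\|\frac{\partial x_c}{\partial\chi_w}\Bigr\|_\kappa\leq C,\qquad\Bigl\|\frac{\partial^2H}{\partial\sigma_b\partial\chi_w}\Bigr\|_\kappa\leq C.
\end{equation}
None of the constants depends on $m$ or $L$.

\section{A covariance estimate}\label{app:cov}

Consider a probability measure proportional to $e^{-H}\prod_ad\pi_a(\sigma_a)$, where the $\pi_a$ are arbitrary probability measures on $[0,q]$. Point masses are allowed, so this class is closed under fixing spins. For a bounded function $G$, let $\delta_a(G)$ be its largest change when only $\sigma_a$ changes. We show that, for small $\varepsilon$ and after decreasing $\kappa$, there is a non-negative kernel $D$ with
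\begin{equation}\label{cov}
|\Cov(G,V)|\leq\sum_{a,b}\delta_a(G)D_{ab}\delta_b(V),\qquad\|D\|_\kappa\leq C.
\end{equation}
The argument combines the coupling of \cite{BFG} along a line with Dobrushin's method across the lines, cf.\ \cite{Foellmer}.

We first fix all spins outside one line, and reveal the spins on that line in the order of time. Suppose that two pasts agree in their last $j$ spins. By \eqref{Jbound}, the difference of the two energies has oscillation at most $Ce^{-\kappa j}$ as a function of the future. The next spins can thus be coupled so that they differ with probability at most
\[
\vartheta_j=1-\exp(-Ce^{-\kappa j}).
\]
The length of the current run of agreements then dominates the Markov chain that moves from $j$ to $0$ with probability $\vartheta_j$, and to $j+1$ otherwise. Let $\varsigma$ be the first return time of this chain to $0$. It is infinite with probability $\prod_j(1-\vartheta_j)>0$, and it equals $n$ with probability at most $\vartheta_{n-1}$. Hence $\E[e^{\beta\varsigma};\varsigma<\infty]<1$ for some $\beta>0$. Summing over the number of returns shows that the chain is at $0$ after $n$ steps with probability at most $Ce^{-\beta n}$.

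It follows that the martingale increment of $G$ at time $p$ is bounded by $C\sum_{p'\geq p}e^{-\beta(p'-p)}\delta_{p'}(G)$, and the same holds for $V$. Summing the products of the increments gives \eqref{cov} on a single line, with the kernel $Ce^{-\beta|p-p'|}$. Let $D^0$ be equal to this kernel on each line and zero between different lines. We decrease $\kappa$ to at most $\beta/2$, so that $\|D^0\|_\kappa\leq C$. Finally we choose $\varepsilon$ so small that $W=D^0J^{\rm off}$ satisfies $\|W\|_\kappa\leq1/2$.

Let $\E_i$ and $\Cov_i$ denote the expectation and covariance conditional on the spins outside line $i$. Let $b$ lie outside this line. Moving $\sigma_b$ changes the function $G$ by at most $\delta_b(G)$. It also changes the measure, and the corresponding derivative of the expectation is $-\Cov_i(G,\partial H/\partial\sigma_b)$. The estimate on one line gives
\begin{equation}
\delta_b(\E_iG)\leq\delta_b(G)+\sum_{a\in\text{line }i}\delta_a(G)W_{ab}.
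\end{equation}
For $b$ on line $i$ we have $\delta_b(\E_iG)=0$. Viewing $\delta(G)$ as a row vector, we see that $\mathcal P=N^{-1}\sum_i\E_i$ satisfies
\[
\delta(\mathcal PG)\leq\delta(G)\bigl[1-(1-W)/N\bigr].
\]
In particular $\mathcal P^nG$ converges uniformly to $\E G$. A telescopic sum then gives
\begin{equation}
\Cov(G,V)=\frac1N\sum_{n\geq0}\sum_i\E\Cov_i(\mathcal P^nG,V).
\end{equation}
We use the estimate on one line once more and sum the geometric series. This proves \eqref{cov} with $D=(1-W)^{-1}D^0$.

\section{Derivation of (P1)--(P4)}\label{app:prop}

Throughout this appendix $x_0$ has Lebesgue distribution. If $\chi$ depends on a parameter $\theta$, then
\begin{equation}\label{interp}
\frac{d}{d\theta}\E G=\E\,\partial_\theta G-\Cov(G,\partial_\theta H),
\end{equation}
where the derivatives on the right are taken at fixed spins.

\medskip
\noindent\emph{Property} (P1). A $C^2$ expanding map of a compact connected manifold has a unique absolutely continuous invariant probability measure, which is ergodic and has a positive density \cite{KS}. Translation invariance follows from uniqueness. For the rate we take the final time $m+m'$, with $\chi=\theta$ during the first $m'$ steps and $\chi=1$ afterwards. The last point of the orbit has the law $F^m_*\Leb$ for $\theta=0$ and $F_*^{m+m'}\Leb$ for $\theta=1$. Let $G$ be the indicator function of an event for this point. It depends only on the $N$ final spins, and these have distance at least $m$ from the sites where $\chi$ varies. By \eqref{chibound} and \eqref{cov}, the derivative \eqref{interp} is at most $CNe^{-\kappa m}$ in modulus. So $F^m_*\Leb$ converges at this rate in total variation. The limit is invariant and absolutely continuous, hence equal to $\mu_L$.

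\medskip
\noindent\emph{Property} (P2). Let $p\leq p'$ and take $m=p'$. We condition on all spins except $\sigma_{m,j}=x_{m,j}$. Its conditional density is bounded, because $\partial H/\partial\sigma_{m,j}$ is bounded. The derivative of $x_{p,i}$ with respect to this spin vanishes if $p=m$. For $p<m$ its modulus is at most $(\lambda-|U|\varepsilon)^{-1}<1$, since this number bounds $DF^{-1}$ in the maximum norm. Thus $x_{m,j}-x_{p,i}$ has a derivative between two positive constants. It lies within $\rho$ of an integer only on a set of length at most $C\rho$.

\medskip
\noindent\emph{Property} (P3). We evaluate $G=G_k$ on $x_{m-t},\ldots,x_m$, so that it depends on $N(t+1)$ spins. By \eqref{Rbound},
\begin{equation}
\delta_a(G)\leq A\sum_c\log\bigl(1+Ce^{-\kappa|a-c|}/\eta\bigr)\leq CA\log^{d+2}(1/\eta).
\end{equation}
We reveal these spins one at a time, as in \cite{Kuelske}. Moving the value of the current spin $\sigma_a$ changes the conditional expectation of $G$ by at most
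\[
\delta_a(G)+\sum_c\delta_c(G)(DJ)_{ca}\leq C\max_c\delta_c(G).
\]
Here we applied \eqref{cov} with $V=\partial H/\partial\sigma_a$ and with the revealed spins fixed. The Azuma--Hoeffding inequality now gives
\[
\log\E\,e^{y(G-\E G)}\leq Cy^2NtA^2\log^{2d+4}(1/\eta)\qquad(y\in\R).
\]
We bound $\exp(y\max_k(G_k-\E G_k))$ by the sum over $k$ and optimise $y>0$. This gives (P3) for the law $F_*^{m-t}\Leb$. The claim follows from (P1) as $m\to\infty$.

\medskip
\noindent\emph{Property} (P4). Let $Q$ be the cube $|i|_\infty\leq L/3$. On either lattice we put $\chi_{p,i}=1$ if $i+U\subset Q$, and $\chi_{p,i}=\theta$ otherwise. For $\theta=0$ the sites in $Q$ form a closed system, which is the same for both lattices. We again evaluate $G$ on $x_{m-t},\ldots,x_m$. By approximation we may assume that $G$ is smooth. It depends on at most $CtL^d$ coordinates, all at distance at least $L/7$ from the sites where $\chi$ varies. By \eqref{Rbound}, \eqref{chibound} and \eqref{cov}, both terms in \eqref{interp} are at most $CtL^de^{-\kappa L/7}$ in modulus, uniformly in $m$. We integrate over $\theta$ on both lattices, let $m\to\infty$ and rename $\kappa$.

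\end{document}
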